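\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hmin}{H_{\min}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Optimal input states for products of conjugate random unitary channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study tensor products of a random unitary channel and its complex conjugate, with a fixed number $k$ of unitary operators and a large input dimension, under no assumption on the input state. We show that the set of all output states converges almost surely, and we describe its limit. For $k\geq 299$ equal weights, and for general weights under an explicit condition, we prove that the Bell state is an asymptotically optimal input and that products of Bell states are optimal for every tensor power. This gives the exact limit of the minimum output entropy and proves Hastings' additivity conjecture for these conjugate pairs in the limit of large dimension. For $k\leq160$ equal weights the Bell state is not optimal. The proofs use an entropy bound which is additive under tensor products, and a strong convergence theorem for Haar unitary matrices acting on several tensor legs. The latter also proves the random Akemann--Ostrand conjecture of Hayes, Jekel and Kunnawalkam Elayavalli.
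\end{abstract}

\maketitle

\section{Introduction}

A random unitary channel applies to its input one of $k$ unitary operators on $\C^n$, the $i$-th one with probability $w_i$:
$$\Phi(\rho)=\sum_{i=1}^k w_iU_i\rho U_i^*.$$

Channels of this form, with independent Haar distributed $U_i$, were used by Hastings \cite{hastings} to show that the minimum output entropy $\Hmin$ is not additive. Like Hayden and Winter \cite{hw}, he sent the Bell state through the conjugate pair $\Phi\otimes\bar\Phi$. This bounds $\Hmin(\Phi\otimes\bar\Phi)$ from above and raises two questions. Is the Bell state the best input? Does entanglement between several copies of the pair help? Hastings conjectured that it does not help, that is,
\begin{equation}\label{eq:conj}
\Hmin\big((\Phi\otimes\bar\Phi)^{\otimes r}\big)=r\,\Hmin(\Phi\otimes\bar\Phi);
\end{equation}
see the discussion in \cite{fn}.

Collins, Fukuda and Nechita \cite{cfn2} computed the limiting output spectrum of $\Phi\otimes\bar\Phi$ for a class of ``well behaved'' inputs. For channels defined by Haar isometries, Bell states were shown to be optimal among such inputs in \cite{cfn1} and, for all $r$, by Fukuda and Nechita \cite{fn}. In these works the input is chosen before the channel is drawn. A minimizer depends on the channel, so they give no lower bound on $\Hmin$. All inputs can be handled for a single channel \cite{cfn3,bcn,collins}. Recent work has produced much larger and more explicit violations of additivity \cite{llnw,lw,wang,clw}, with the Bell state again serving as a test input. To our knowledge, no matching lower bound was available for the product channel.

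We treat all inputs, including those that depend on the channel. Here is a summary of our results; the precise statements are Theorems \ref{thm:sets} and \ref{thm:entropy} and their corollaries.

\begin{theorem}
Fix $k$ and $w$, and let $n\to\infty$. The following holds almost surely.

For all $a$ and $b$, the set of output states of the channel complementary to $\Phi^{\otimes a}\otimes\bar\Phi^{\otimes b}$ converges to a deterministic convex set, described in terms of the free group.

If $w_i=1/k$ and $k\geq299$, then for every $r\geq1$
$$\Hmin\big((\Phi\otimes\bar\Phi)^{\otimes r}\big)\longrightarrow r\Big(2\log k-\frac{\log k}{k}\Big),$$
which is the value given by a product of Bell states. For $r=1$, the overlap of any asymptotically optimal input with the Bell state tends to one. Bell states remain optimal for all weights satisfying condition \eqref{eq:condition} below.
\end{theorem}

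Thus \eqref{eq:conj} holds in the limit $n\to\infty$. A restriction on $k$ is needed for the optimality of the Bell state, which fails for $2\leq k\leq160$ (Proposition \ref{prop:small}). We do not settle the range $161\leq k\leq298$.

The first tool is a strong convergence theorem. Following \cite{ht,cm}, strong convergence has been proved for independent matrices acting on different legs of a tensor product \cite{bc,cgv}, and for one family acting diagonally on all legs \cite{boc,mdls}. We need the \emph{same} matrices to act separately on each leg. Outlying eigenvalues then appear, and for two legs their description was conjectured by Hayes, Jekel and Kunnawalkam Elayavalli \cite[Conjecture 1.1]{hjk}. Theorem \ref{thm:strong} treats any number of legs and implies that conjecture.

The second tool is a lower bound on the entropy in terms of a weighted Schatten $4$-norm. It builds on the use of Haagerup's inequality \cite{haagerup} by Collins \cite{collins} and by Collins and Youn \cite{cy}, and on the multiplicativity argument of King, Nathanson and Ruskai \cite{knr} for entrywise positive maps. The new feature is the choice of weights, which makes the bound an equality at the Bell state while keeping it additive.

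The paper is organised as follows. Section \ref{sec:model} introduces the channels and their limits. Section \ref{sec:diagrams} develops a diagram calculus and proves strong convergence. Section \ref{sec:sets} deduces the convergence of output sets, and Section \ref{sec:entropy} computes the minimum output entropy. Section \ref{sec:conclusions} contains some concluding remarks.

\section{Random unitary channels}\label{sec:model}

\subsection{The model}
We fix $k\geq2$ and positive weights $w_1,\dots,w_k$ with sum one. For each $n$, the matrices $U_1,\dots,U_k\in\mathcal U(n)$ are independent and Haar distributed; their joint law for different $n$ is arbitrary. They define the channel $\Phi_n$, and their entrywise conjugates define $\bar\Phi_n$. We write $H$ for the Shannon and von Neumann entropies, with natural logarithms, and $\Hmin(\Phi)=\min_\rho H(\Phi(\rho))$. We put $[k]=\{1,\dots,k\}$ and
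\begin{equation}\label{eq:parameters}
\mu=\max_i w_i,\qquad q=\sum_i w_i^2\leq\mu,\qquad \Delta=\sum_i w_i^2\log\frac{q}{w_i^2}.
\end{equation}
For equal weights, $\mu=q=1/k$ and $\Delta=(\log k)/k$.

\subsection{Tensor products and complementary channels}
Fix $a,b\geq0$ with $L=a+b\geq1$. We call the first $a$ factors of $(\C^n)^{\otimes L}$ \emph{top legs} and the others \emph{bottom legs}. Let $U_{i,s}$ act on the leg $s$, as $U_i$ if $s$ is a top leg and as $\bar U_i$ otherwise. For $\mathbf i\in[k]^L$ put $U_{\mathbf i}=\prod_sU_{i_s,s}$ and $w_{\mathbf i}=\prod_sw_{i_s}$. The channel complementary to $\Phi_n^{\otimes a}\otimes\bar\Phi_n^{\otimes b}$ is
$$\Theta_n:M_{n^L}(\C)\to M_{k^L}(\C),\qquad \Theta_n(\rho)_{\mathbf i\mathbf j}=\sqrt{w_{\mathbf i}w_{\mathbf j}}\,\Tr(\rho\,U_{\mathbf j}^*U_{\mathbf i}).$$
On pure inputs the two channels have the same non-zero output eigenvalues. By concavity of $H$, they have the same minimum output entropy.

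Let $\phi_n=n^{-1/2}\sum_u|u\rangle\otimes|u\rangle$ be the Bell state. For a top leg $s$ and a bottom leg $s'$, let $E_{ss'}$ act as the projection $\phi_n\phi_n^*$ on these two legs and as the identity elsewhere. The observable
$$N=\sum_{s,s'}E_{ss'}$$
plays the role of the number of Bell pairs in the input.

\subsection{The limiting operators}
Let $\F$ be the free group on $g_1,\dots,g_k$, with neutral element $e$. For $g\in\F$, let $U_g$ be the corresponding word in the $U_i$. By almost sure asymptotic freeness \cite{hp},
\begin{equation}\label{eq:free}
n^{-1}\Tr U_g\longrightarrow0\qquad\text{for all }g\neq e.
\end{equation}

\begin{definition}
A \emph{matching} $\pi$ is a possibly empty set of disjoint pairs $(s,s')$, each made of a top leg and a bottom leg. Its \emph{blocks} are these pairs and the unmatched legs. Let $\mathcal H_\pi$ be the tensor product of one copy of $\ell^2(\F)$ for each block. The operator $U^\pi_{i,s}$ acts on the block containing $s$ by
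$$\delta_x\mapsto\delta_{g_ix}\quad(s\text{ a top leg}),\qquad \delta_x\mapsto\delta_{xg_i^{-1}}\quad(s\text{ a bottom leg}).$$
If $(s,s')\in\pi$, then $E^\pi_{ss'}$ acts on this block as the projection onto $\delta_e$. Otherwise $E^\pi_{ss'}=0$.
\end{definition}

Given a non-commutative $*$-polynomial $P$ in the symbols $U_{i,s}$ and $E_{ss'}$, we write $P^{(n)}$ and $P^\pi$ for its values on $(\C^n)^{\otimes L}$ and on $\mathcal H_\pi$. To a unit vector $\xi\in\mathcal H_\pi$ we associate the state
$$Z^\pi(\xi)_{\mathbf i\mathbf j}=\sqrt{w_{\mathbf i}w_{\mathbf j}}\,\langle U^\pi_{\mathbf j}\xi,U^\pi_{\mathbf i}\xi\rangle .$$

For $a=b=1$ and $\pi=\{(1,2)\}$, the state $Z_{\mathrm{Bell}}=Z^\pi(\delta_e)$ is the Gram matrix of the vectors $\sqrt{w_iw_j}\,\delta_{g_ig_j^{-1}}$. By \eqref{eq:free} it is the limit of $\Theta_n(\phi_n\phi_n^*)$. Its non-zero eigenvalues are $q$ and the $w_iw_j$ with $i\neq j$, as found in \cite{cfn2}. Hence
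\begin{equation}\label{eq:bell}
H(Z_{\mathrm{Bell}})=2H(w)-\Delta.
\end{equation}

\section{Diagram calculus for matrices acting on several legs}\label{sec:diagrams}

The main result of this section is the following.

\begin{theorem}\label{thm:strong}
Almost surely, for every $*$-polynomial $P$ in the $U_{i,s}$ and $E_{ss'}$,
$$\lim_{n\to\infty}\|P^{(n)}\|=\max_\pi\|P^\pi\|.$$
\end{theorem}

Before the proof, let us derive \cite[Conjecture 1.1]{hjk}. That conjecture is the statement below, restricted to vectors $\psi=(X\otimes I)\phi_n$ with $X$ bounded in operator norm.

\begin{corollary}
Let $a=b=1$. Almost surely, for every $*$-polynomial $P$ in the $U_{i,s}$,
$$\inf_{S\subset\F\text{ finite}}\ \limsup_{n\to\infty}\ \sup\big\{\|P^{(n)}\psi\|:\ \|\psi\|\leq1,\ \psi\perp(U_g\otimes I)\phi_n\text{ for all }g\in S\big\}\leq\|P^\emptyset\|,$$
where $\|P^\emptyset\|$ is the norm on $\ell^2(\F)\otimes\ell^2(\F)$.
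\end{corollary}

\begin{proof}
The polynomial $Q=\sum_{g\in S}(U_g\otimes I)E_{12}(U_g\otimes I)^*$ vanishes on the vectors $\psi$ above. We have $Q^\emptyset=0$, and for $\pi=\{(1,2)\}$ the operator $Q^\pi$ is the projection onto $\ell^2(S)$. By Theorem \ref{thm:strong}, the upper limit is at most $\max(\|P^\emptyset\|,\|P^\pi(1-Q^\pi)\|)$. The infimum over $S$ of the second term is the essential norm of $P^\pi$. The theorem of Akemann and Ostrand \cite{ao75} states that this essential norm is at most $\|P^\emptyset\|$. (It is stated for two generators, and passes to $\F$ by embedding $\F$ in that group.)
\end{proof}

\subsection{Diagrams for Gaussian matrices}
We first consider independent GUE matrices $G_1,\dots,G_k$, normalized by $\E|(G_i)_{uv}|^2=1/n$. Let $G_{i,s}$ act as $G_i$ on a top leg $s$, and as $\bar G_i=G_i^T$ on a bottom leg.

Let $\mathcal F$ be the full Fock space, with orthonormal basis the words in the alphabet $[k]$, and let $\Omega$ be the empty word. The isometries $\mathsf l_i$ and $\mathsf r_i$ add the letter $i$ at the left and at the right end of a word. For a matching $\pi$, take one copy of $\mathcal F$ for each block. Let $G_{i,s}^\pi$ act on the block of $s$ as $\mathsf l_i+\mathsf l_i^*$ (top leg) or $\mathsf r_i+\mathsf r_i^*$ (bottom leg). Define $E^\pi_{ss'}$ as before, with $\Omega$ in place of $\delta_e$.

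\begin{proposition}\label{prop:gue}
Almost surely, $\limsup_n\|P^{(n)}\|\leq\max_\pi\|P^\pi\|$ for every polynomial $P$ in the $G_{i,s}$ and $E_{ss'}$.
\end{proposition}

The idea is to let $P^{(n)}$ act on matrix-valued polynomials of low degree, which are spanned by almost orthonormal diagrams. For the approximate orthogonality of permutation tensors see \cite{harrow}, and for its use with invariant Hermite polynomials see \cite{kmw}. The diagrams of degree zero already appear in \cite{fn}.

\begin{proof}
\textbf{Step 1: creation operators.} Consider the $M_{n^L}(\C)$-valued polynomials in the entries of the $G_i$, with scalar product $n^{-L}\E\Tr X^*Y$. By the Wiener chaos decomposition \cite{janson}, this space is the algebraic direct sum
$$\bigoplus_{d\geq0}\Sym^d(\mathfrak h)\otimes M_{n^L}(\C),$$
where $\mathfrak h$ has the orthonormal basis $\sqrt n\,(G_i)_{uv}$. Multiplication by $f\in\mathfrak h$ is $c(f)+c(\bar f)^*$, where $c(f)\eta=\sqrt{d+1}\,\Sym(\eta\otimes f)$ in degree $d$ and $\Sym$ is the average over the symmetric group. Left multiplication by $G_{i,s}$ is therefore $A_{i,s}+A_{i,s}^*$, where $A_{i,s}=\sqrt{d+1}\,\Sym\circ\tilde A_{i,s}$ in degree $d$ and
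$$\tilde A_{i,s}(\eta\otimes X)=\sum_{u,v}\eta\otimes(G_i)_{uv}\otimes\big(|u\rangle\langle v|\big)_sX$$
for a top leg. For a bottom leg, $|u\rangle\langle v|$ is replaced by $|v\rangle\langle u|$.

\textbf{Step 2: diagrams.} The coordinates of an element of $\mathfrak h^{\otimes d}\otimes M_{n^L}(\C)$ are indexed by $d$ letters in $[k]$ and $2(d+L)$ indices in $[n]$. We draw $d$ numbered Gaussian boxes and $L$ legs, and represent each index by a white or a black label:
\begin{itemize}
\item for a Gaussian box, $u$ is white and $v$ is black;
\item for a top leg, the row index is black and the column index is white;
\item for a bottom leg, the row index is white and the column index is black.
\end{itemize}
A \emph{diagram} $D$ of degree $d$ consists of a letter for each Gaussian box and a system of wires joining the white labels bijectively to the black ones. The wires form a permutation $\sigma\in\mathcal S_{d+L}$. Let $T_D$ be the tensor whose coordinate is $n^{-d/2}$ if the letters are those of $D$ and the indices agree along every wire, and is zero otherwise. The identity matrix is $T_D$ for a diagram of degree zero.

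If $D$ and $D'$ have different letters, then $T_D\perp T_{D'}$. Otherwise
\begin{equation}\label{eq:gram}
\langle T_D,T_{D'}\rangle=n^{-|\sigma^{-1}\sigma'|},
\end{equation}
where $|\tau|$ is $d+L$ minus the number of cycles of $\tau$. The following rules are read off the definitions.
\begin{enumerate}
\item[(i)] $\tilde A_{i,s}T_D=T_{D+(i,s)}$, where $D+(i,s)$ is obtained by inserting a new box, with number $d+1$ and letter $i$, in the wire attached to the row label of $s$.
\item[(ii)] $\tilde A_{i,s}^*T_D$ is a scalar multiple of some $T_{D'}$, since $\tilde A_{i,s}^*$ contracts a white index of the tensor with a black one.
\item[(iii)] $E_{ss'}T_D=T_D$ if a wire joins the row labels of $s$ and $s'$. Otherwise $E_{ss'}T_D=n^{-1}T_{D'}$, where $D'$ joins these two labels to each other and their former partners to each other. The map $D\mapsto D'$ is at most $(d+L)$-to-one.
\end{enumerate}

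The group $\mathcal S_d$ renumbers the Gaussian boxes. Let $\D_d$ be the space of $\mathcal S_d$-invariant vectors in $\ell^2(\text{diagrams of degree }d)$. The equivariant map $\delta_D\mapsto T_D$ restricts to a map $J_d:\D_d\to\Sym^d(\mathfrak h)\otimes M_{n^L}(\C)$. By (i)--(iii), the space $\mathcal I=\bigoplus_dJ_d\D_d$ is stable under $A_{i,s}$, $A^*_{i,s}$ and $E_{ss'}$. Moreover,
\begin{equation}\label{eq:intertwine}
A_{i,s}J_d=J_{d+1}C_{i,s},\qquad E_{ss'}J_d=J_d(E'_{ss'}+n^{-1}B_{ss'}),\qquad\|B_{ss'}\|\leq\sqrt{d+L}.
\end{equation}
Here $C_{i,s}$ is the map $\delta_D\mapsto\delta_{D+(i,s)}$ followed by $\sqrt{d+1}\,\Sym$, and $E'_{ss'}$ projects onto the diagrams of the first kind in (iii). These two operators do not depend on $n$.

\textbf{Step 3: the limiting action.} Follow the wires of $D$, crossing each Gaussian box from one of its labels to the other. We obtain some closed loops and $L$ strands, each running from a black label of a leg to a white label of a leg. Read in this direction, each strand carries a word. An $\mathcal S_d$-orbit of diagrams is specified by the pairing of the ends of the strands, the isomorphism class of the collection of loops with their letters, and the $L$ words.

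The vectors
$$f_D=\big(d!/|\mathrm{Stab}\,D|\big)^{1/2}\Sym\delta_D,$$
one for each orbit, form an orthonormal basis of $\D_d$. A renumbering that fixes $D$ fixes every box on a strand. Thus $\mathrm{Stab}\,D$ is the automorphism group of the loops, and it is unchanged when we pass to $D+(i,s)$. It follows that
$$C_{i,s}f_D=f_{D+(i,s)}.$$

Fix the pairing of the ends and the class of the loops. The corresponding vectors $f_D$ span a copy of $\mathcal F^{\otimes L}$. On it, $C_{i,s}$ acts on the strand attached to the row label of $s$, as $\mathsf l_i$ for a top leg and as $\mathsf r_i$ for a bottom leg. Let $\pi$ be the set of pairs $(s,s')$ whose row labels are the two ends of one strand. Then $C_{i,s}+C_{i,s}^*$ and $E'_{ss'}$ act as $G^\pi_{i,s}$ and $E^\pi_{ss'}$, tensored with the identity on the remaining strands. Hence $P$, evaluated at these operators on $\bigoplus_d\D_d$, has norm at most $M:=\max_\pi\|P^\pi\|$.

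\textbf{Step 4: comparison.} By \eqref{eq:gram}, uniformly in $d\leq n^{1/4}$,
$$\|J_d^*J_d-1\|\leq\sum_{\tau\neq\mathrm{id}}n^{-|\tau|}=\prod_{j=1}^{d+L-1}\Big(1+\frac jn\Big)-1=O(n^{-1/2}).$$
For large $n$, put $R_d=(J_d^*J_d)^{1/2}$. Then $Y_d=J_dR_d^{-1}$ is unitary from $\D_d$ onto $J_d\D_d$, and \eqref{eq:intertwine} gives, for $d+1\leq n^{1/4}$,
$$Y_{d+1}^*A_{i,s}Y_d=R_{d+1}C_{i,s}R_d^{-1}=C_{i,s}+O(n^{-1/2}),\qquad Y_d^*E_{ss'}Y_d=E'_{ss'}+O(n^{-1/2}).$$
Since $\mathcal I$ is stable under $A^*_{i,s}$, the action of $A_{i,s}^*$ on $\mathcal I$ is described by the adjoint of the first relation. Each error operator shifts the degree by a fixed amount, so these bounds also hold on the direct sum over $d$. Consequently
$$\|P^{(n)}X\|\leq\big(M+O(n^{-1/2})\big)\|X\|\qquad\text{for all }X\in\mathcal I\text{ of degree at most }n^{1/4}-\deg P,$$
with a constant depending only on $P$ and $L$.

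Replacing $P$ by $P^*P$, we may assume that $P$ is self-adjoint. Apply the last bound $p=\lceil\log^2n\rceil$ times, starting from the identity matrix:
$$\E\|P^{(n)}\|^{2p}\leq\E\Tr(P^{(n)})^{2p}\leq n^L\big(M+O(n^{-1/2})\big)^{2p}.$$
By Markov's inequality, the probabilities $\mathbb P(\|P^{(n)}\|>M+\epsilon)$ are summable for every $\epsilon>0$. The Borel--Cantelli lemma proves the claim for all polynomials with rational complex coefficients. In particular $\limsup_n\|G_i\|\leq2$, and the general case follows by approximating the coefficients.
\end{proof}

\subsection{From Gaussian to Haar unitary matrices}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
\textbf{Step 1: upper bound.} We use the coupling of Collins and Male \cite{cm}. On an enlarged probability space, write $U_i=V\diag(\exp(2\pi\mathrm i\theta_j))V^*$, with $0\leq\theta_1\leq\dots\leq\theta_n<1$ and with $V$ Haar distributed and independent of $\theta$. Take an independent ordered GUE spectrum $(\lambda_j)$ and put $G_i=V\diag(\lambda_j)V^*$. Doing this independently for each $i$ gives independent GUE matrices.

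Let $F$ be the distribution function of the semicircle law and $f=\exp(2\pi\mathrm iF)$. The empirical distributions of the $\theta_j$ and of the $\lambda_j$ converge almost surely to the uniform and semicircle laws. These have continuous distribution functions, so $\theta_j-j/n$ and $F(\lambda_j)-j/n$ tend to zero uniformly in $j$. Therefore
$$\|U_i-f(G_i)\|\to0,\qquad\|\bar U_i-\bar f(\bar G_i)\|\to0.$$
Approximate $f$ uniformly by polynomials on $[-3,3]$ and apply Proposition \ref{prop:gue}. We find that $\limsup\|P^{(n)}\|$ is at most the maximum over $\pi$ of the norm of $P$ evaluated at $f(G^\pi_{i,s})$ (top legs), $\bar f(G^\pi_{i,s})$ (bottom legs) and $E^\pi_{ss'}$.

The $x_i=\mathsf l_i+\mathsf l_i^*$ form a free semicircular family. The space $\mathcal F$ is the $L^2$-space of the von Neumann algebra they generate, with trace vector $\Omega$, and $\mathsf r_i+\mathsf r_i^*$ is right multiplication by $x_i$ \cite{vdn}. The $u_i=f(x_i)$ are free Haar unitaries. They generate the same algebra, because $f$ is injective on $(-2,2)$. Hence $\delta_g\mapsto u_g\Omega$ identifies $\ell^2(\F)$ with $\mathcal F$, and it turns the operators above into $U^\pi_{i,s}$ and $E^\pi_{ss'}$.

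\textbf{Step 2: lower bound.} Fix $\pi$, and give each unmatched leg an auxiliary partner $\C^n$ of the opposite type. For a basis vector $\delta_x$ of $\mathcal H_\pi$, with coordinates $x_c$ indexed by the blocks, put
$$\iota_n\delta_x=\bigotimes_c(U_{x_c}\otimes I)\phi_n.$$
Since $(I\otimes\bar U)\phi_n=(U^*\otimes I)\phi_n$, we have $U_{i,s}\iota_n=\iota_nU_{i,s}^\pi$. By \eqref{eq:free}, the vectors $\iota_n\delta_x$ are asymptotically orthonormal, and $E_{ss'}\iota_n\delta_x-\iota_nE^\pi_{ss'}\delta_x\to0$ for $(s,s')\in\pi$. For $(s,s')\notin\pi$, the reduced state of $\iota_n\delta_x$ on the legs $s,s'$ is maximally mixed, so $\|E_{ss'}\iota_n\delta_x\|=1/n$. Thus $\|P^{(n)}\iota_n\xi\|\to\|P^\pi\xi\|$ and $\|\iota_n\xi\|\to\|\xi\|$ for every finitely supported $\xi$. This gives $\liminf\|P^{(n)}\|\geq\|P^\pi\|$.
\end{proof}

\section{Output sets for products of conjugate channels}\label{sec:sets}

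We record each output together with the number of Bell pairs in the input:
\begin{align*}
\K_n&=\big\{\big(\Theta_n(\rho),\Tr(\rho N)\big):\rho\text{ a state on }(\C^n)^{\otimes L}\big\},\\
\K&=\overline{\mathrm{conv}}\,\big\{\big(Z^\pi(\xi),\langle\xi,N^\pi\xi\rangle\big):\pi\text{ a matching},\ \xi\in\mathcal H_\pi,\ \|\xi\|=1\big\}.
\end{align*}
The case $L=1$ of the next theorem is due to Collins, Fukuda and Nechita \cite{cfn3}.

\begin{theorem}\label{thm:sets}
For all $k,w,a,b$, almost surely $\K_n\to\K$ in the Hausdorff distance. In particular, the output set of $\Theta_n$ converges, and
$$\lim_{n\to\infty}\Hmin\big(\Phi_n^{\otimes a}\otimes\bar\Phi_n^{\otimes b}\big)=\min_\pi\ \inf_{\|\xi\|=1}H(Z^\pi(\xi)).$$
\end{theorem}

Let us locate the earlier result inside $\K$. For $a=b=1$, put $W=\diag(w_i)$. Mixing $Z_{\mathrm{Bell}}$ with $Z^\emptyset(\delta_e\otimes\delta_e)=W\otimes W$ gives the segment
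$$\big(\nu Z_{\mathrm{Bell}}+(1-\nu)W\otimes W,\ \nu\big),\qquad0\leq\nu\leq1.$$
The spectra along this segment are those found in \cite[Theorem 5.2]{cfn2}, with $\nu$ the squared overlap with the Bell state.

\begin{proof}
For a self-adjoint matrix $A\in M_{k^L}(\C)$ and $\tau\in\mathbb R$, let
$$P=\sum_{\mathbf i,\mathbf j}A_{\mathbf j\mathbf i}\sqrt{w_{\mathbf i}w_{\mathbf j}}\,U_{\mathbf j}^*U_{\mathbf i}+\tau N.$$
The maximum of $\Tr(AZ)+\tau\nu$ over $(Z,\nu)\in\K_n$ is the largest eigenvalue of $P^{(n)}$. Its maximum over $\K$ is $\max_\pi\max\mathrm{spec}(P^\pi)$. Theorem \ref{thm:strong}, applied to $P$ plus a large constant, shows that the first quantity converges to the second. For uniformly bounded compact convex sets in finite dimension, pointwise convergence of the support functions implies Hausdorff convergence. The last assertion follows because $H$ is continuous and concave.
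\end{proof}

\section{Minimum output entropy for products of conjugate channels}\label{sec:entropy}

\subsection{Optimality of Bell states}
With the notation \eqref{eq:parameters}, put
$$\gamma=\Big(4\log2+\frac1{16}\Big)\mu+4\mu^2.$$
The next theorem says that each Bell pair in the input lowers the output entropy by at most $\Delta$, and each remaining leg by at most $\gamma$.

\begin{theorem}\label{thm:entropy}
Assume $\mu\leq1/40$. Almost surely there is a sequence $\epsilon_n\to0$ such that, for every input state $\rho$ and with $\nu=\Tr(\rho N)$,
\begin{equation}\label{eq:main}
H(\Theta_n(\rho))\geq LH(w)-\nu\Delta-(L-2\nu)\gamma-\epsilon_n.
\end{equation}
\end{theorem}

We first draw the consequences.

\begin{corollary}\label{cor:bell}
Assume that
\begin{equation}\label{eq:condition}
\Delta\geq5.7\,\mu.
\end{equation}
For equal weights, this means $k\geq299$. Then $\Delta>2\gamma$ and, almost surely, for every $r\geq1$,
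$$\lim_{n\to\infty}\Hmin\big((\Phi_n\otimes\bar\Phi_n)^{\otimes r}\big)=r\,(2H(w)-\Delta).$$
If the entropy of $\Theta_n(\rho_n)$ tends to this value, then $\Tr(\rho_nN)\to r$. For $r=1$, this reads $\langle\phi_n,\rho_n\phi_n\rangle\to1$.
\end{corollary}

\begin{proof}
Since $q\leq\mu$, we have $\Delta\leq\max_{0<u\leq\mu}u\log(\mu/u^2)$. The function $u\log(\mu/u^2)$ increases up to $u=\sqrt\mu\exp(-1)$, where it has its maximum $2\sqrt\mu\exp(-1)$. If $\mu>\exp(-2)$, this gives $\Delta<2\mu$, contradicting \eqref{eq:condition}. So $\mu\leq\exp(-2)$ and $\Delta\leq\mu\log(1/\mu)$. As $298<\exp(5.7)<299$, condition \eqref{eq:condition} forces $\mu<1/298$. Hence
$$2\gamma/\mu=8\log2+\tfrac18+8\mu<5.6702+0.0269<5.7.$$
For $a=b=r$, inequality \eqref{eq:main} becomes
$$H(\Theta_n(\rho))\geq r(2H(w)-\Delta)+(r-\nu)(\Delta-2\gamma)-\epsilon_n.$$
Since $N^\pi\leq r$, Theorem \ref{thm:sets} gives $\nu\leq r+o(1)$ uniformly in $\rho$. This proves the lower bound and the last assertions. The input $\phi_n^{\otimes r}$ gives the matching upper bound, by \eqref{eq:bell}.
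\end{proof}

Taking $b=0$ in Theorem \ref{thm:entropy}, we see that the violation of additivity persists at a linear rate. Linearly growing gaps were obtained for other families of channels in \cite{wang,clw}.

\begin{corollary}
Under \eqref{eq:condition}, almost surely, for every $r\geq1$,
$$\lim_{n\to\infty}\Big[\Hmin(\Phi_n^{\otimes r})+\Hmin(\bar\Phi_n^{\otimes r})-\Hmin\big((\Phi_n\otimes\bar\Phi_n)^{\otimes r}\big)\Big]\geq r(\Delta-2\gamma)>0.$$
\end{corollary}

For small $k$, product inputs do better than the Bell state.

\begin{proposition}\label{prop:small}
For equal weights and $2\leq k\leq160$, almost surely
$$\lim_{n\to\infty}\Hmin(\Phi_n\otimes\bar\Phi_n)\leq2\lim_{n\to\infty}\Hmin(\Phi_n)<2\log k-\frac{\log k}k.$$
\end{proposition}

\begin{proof}
The operator $g_1+\dots+g_k$ has norm $2\sqrt{k-1}$ on $\ell^2(\F)$ \cite{ao76}. Put $x=4(1-1/k)$ and $v=k^{-1/2}(1,\dots,1)$. The limiting output set for $a=1$, $b=0$ then contains a state $Z$ with $\langle v,Zv\rangle=x/k$. Averaging $Z$ over the unitary operators fixing $v$ does not decrease its entropy. The average has the eigenvalues $x/k$ and, $k-1$ times, $y/k$, where $y=(k-2)^2/(k(k-1))$. Therefore
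$$k(\log k-H(Z))\geq x\log x+(k-1)y\log y.$$
We apply $u\log u\geq(u-1)+\frac12(u-1)^2$, valid on $[0,1]$, to $u=1-1/k$ and to $u=y$. Using also $(3k-4)^2\geq(9-15/k)k(k-1)$, we get
$$2k(\log k-H(Z))\geq8\log4-6-\frac{8\log4-9}k-\frac{11}{k^2}\geq5.09-\frac{2.1}k-\frac{11}{k^2}.$$
The right-hand side minus $\log k$ first increases and then decreases with $k$. It is positive at $k=2$ and at $k=160$, hence on the whole range.
\end{proof}

To prove Theorem \ref{thm:entropy} we need one more notion. Let $\mathcal X$ be a countable set. Let $\mathcal A$ be a finite set with positive probability weights $w_{\mathbf i}$, each element of which acts on $\mathcal X$ as a bijection $x\mapsto\mathbf ix$. For a unit vector $\xi\in\ell^2(\mathcal X)$, let $Z(\xi)_{\mathbf i\mathbf j}=\sqrt{w_{\mathbf i}w_{\mathbf j}}\langle\mathbf j\xi,\mathbf i\xi\rangle$. We write $\|\cdot\|_p$ for the Schatten norms.

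\begin{definition}
A \emph{kernel} is a function $K:\mathcal X\times\mathcal A\to(0,\infty)$. For finitely supported $\xi$, let $\Psi_K(\xi)$ be the $\mathcal X\times\mathcal A$ matrix with entry $K(x,\mathbf i)\xi(x)$ in position $(\mathbf ix,\mathbf i)$. The kernel is \emph{contractive} if $\|\Psi_K(\xi)\|_4\leq\|\xi\|$ for all such $\xi$. We put
$$h_K(x)=\sum_{\mathbf i\in\mathcal A}w_{\mathbf i}\log\frac{K(x,\mathbf i)^4}{w_{\mathbf i}^2}.$$
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
The proof uses Lemmas \ref{lem:kernel}, \ref{lem:single} and \ref{lem:pair}, which are established below.

Fix a matching $\pi$. On each pair of $\pi$ take the kernel of Lemma \ref{lem:pair}. On each unmatched leg take the kernel of Lemma \ref{lem:single}, transported by $x\mapsto x^{-1}$ for a bottom leg. By Lemma \ref{lem:kernel}(1), their product $K$ is contractive and
$$h_K(x)\geq LH(w)-\nu(x)\Delta-(L-2\nu(x))\gamma,$$
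where $\nu(x)$ is the number of pairs of $\pi$ at which $x$ has coordinate $e$. The operator $N^\pi$ is multiplication by $\nu(x)$. Hence Lemma \ref{lem:kernel}(2) gives
\begin{equation}\label{eq:limit}
H(Z)\geq LH(w)-\nu\Delta-(L-2\nu)\gamma
\end{equation}
for $(Z,\nu)=(Z^\pi(\xi),\langle\xi,N^\pi\xi\rangle)$ with $\xi$ finitely supported. By continuity and concavity of $H$, inequality \eqref{eq:limit} holds on all of $\K$. We conclude by Theorem \ref{thm:sets} and the uniform continuity of $H$.
\end{proof}

\subsection{An additive entropy bound}
The first part of the next lemma is the argument of \cite{knr}. The second is proved by complex interpolation.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item If $K_1$ and $K_2$ are contractive, then so is $K_1\otimes K_2$, for the product action and the product weights. Moreover $h_{K_1\otimes K_2}(x_1,x_2)=h_{K_1}(x_1)+h_{K_2}(x_2)$.
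\item If $K$ is contractive and $\xi$ is a finitely supported unit vector, then
$$H(Z(\xi))\geq\sum_x|\xi(x)|^2h_K(x).$$
\item Let $K_0$ be a kernel and $u:\mathcal X\to[0,\infty)$. Suppose that $\|\Psi_{K_0}(\xi)\|_4^4\leq1+\sum_x\xi(x)^2u(x)$ for all finitely supported unit vectors $\xi\geq0$. Then $K=K_0(1+u/2)^{-1/2}$ is contractive and $h_K\geq h_{K_0}-u$, with equality where $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a block matrix $M=(M_{y\mathbf i})$ we have
$$\|M\|_4^4=\sum_{y,y',\mathbf i,\mathbf j}\Tr\big(M_{y\mathbf i}^*M_{y\mathbf j}M_{y'\mathbf j}^*M_{y'\mathbf i}\big).$$
By H\"older's inequality, $\|M\|_4\leq\|\hat M\|_4$ for every scalar matrix $\hat M$ with $\hat M_{y\mathbf i}\geq\|M_{y\mathbf i}\|_4$. In particular, contractivity need only be checked for $\xi\geq0$.

(1) The matrix $\Psi_{K_1\otimes K_2}(\xi)$ has the blocks $K_1(x,\mathbf i)\Psi_{K_2}(\xi(x,\cdot))$. With $\eta(x)=\|\xi(x,\cdot)\|$, its $4$-norm is therefore at most $\|\Psi_{K_1}(\eta)\|_4\leq\|\eta\|=\|\xi\|$. The formula for $h$ is immediate.

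(2) For $z\in\C$, let $\Psi(z)$ have the entry $w_{\mathbf i}^{(1-z)/2}K(x,\mathbf i)^z\xi(x)$ in position $(\mathbf ix,\mathbf i)$. Then $\|\Psi(z)\|_2=1$ on the line $\Re z=0$, and $\|\Psi(z)\|_4\leq\|\Psi_K(|\xi|)\|_4\leq1$ on the line $\Re z=1$. Write a singular value decomposition $\Psi(0)=\sum_j\lambda_ju_jv_j^*$ with $\lambda_j>0$. The $\lambda_j^2$ are the non-zero eigenvalues of $Z(\xi)$. The entire function
$$f(z)=\sum_j\lambda_j^{1+z/2}\langle u_j,\Psi(z)v_j\rangle$$
is bounded on the strip $0\leq\Re z\leq1$. Since $\sum\lambda_j^2=1$, H\"older's inequality with exponents $(2,2)$ and $(4/3,4)$ gives $|f|\leq1$ on the two boundary lines. So $|f|\leq1$ on the strip. As $f(0)=1$, we obtain
$$0\geq\Re f'(0)=\frac12\sum_j\lambda_j^2\log\lambda_j+\sum_{x,\mathbf i}w_{\mathbf i}|\xi(x)|^2\log\frac{K(x,\mathbf i)}{\sqrt{w_{\mathbf i}}}=\frac14\Big(\sum_x|\xi(x)|^2h_K(x)-H(Z(\xi))\Big).$$

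(3) The inequality $\sqrt{1+y}\leq1+y/2$ gives $\|\Psi_{K_0}(\xi)\|_4^2\leq\sum_x\xi(x)^2(1+u(x)/2)$. By homogeneity this holds for all $\xi\geq0$, so $K$ is contractive. Finally $h_K=h_{K_0}-2\log(1+u/2)$.
\end{proof}

\subsection{Contractive kernels on the free group}
For $x\in\F$, put $\alpha(x)=i$ if the reduced word of $x$ begins with $g_i^{-1}$, and $\alpha(x)=0$ if there is no such $i$. Put $\beta(x)=\alpha(x^{-1})$, so that $\beta(x)=j$ when $x$ ends with $g_j$. We set $w_0=0$ and write $[\,\cdot\,]$ for the indicator of a condition.

Throughout this subsection, $\xi\geq0$ is a finitely supported unit vector in $\ell^2(\F)$, and
$$t=\xi(e)^2,\quad\epsilon=1-t,\quad p_i=\sum_{\alpha(x)=i}\xi(x)^2,\quad\sigma=\sum_{i=1}^kp_i^2,\quad m=\sum_{i=1}^kw_ip_i.$$
Note that $\sum_ip_i\leq\epsilon$ and $m\leq\mu\epsilon$. We define $p'_j,\sigma',m'$ in the same way with $\beta$ in place of $\alpha$. We shall use twice the inequality
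\begin{equation}\label{eq:square}
(y+z)^2\leq\tfrac54y^2+5z^2.
\end{equation}

We start with a weighted and sharpened form of Haagerup's inequality for words of length two.

\begin{lemma}\label{lem:haagerup}
Let $M_{ii}=0$ and, for $i\neq i'$,
$$M_{ii'}=\sum_{z\in\F}2^{-[\alpha(g_i^{-1}z)=i]-[\alpha(g_{i'}^{-1}z)=i']}\,\xi(g_i^{-1}z)\,\xi(g_{i'}^{-1}z).$$
Then $\|M\|_2^2\leq\frac{25}{16}\epsilon-\frac5{16}t\epsilon-\frac{15}{16}\sigma$.
\end{lemma}

\begin{proof}
We have $\alpha(g_i^{-1}z)=i$ exactly when $z$ does not begin with $g_i$. Split the sum according to whether $z$ begins with $g_i$, with $g_{i'}$, or with neither. This gives $M=\frac12(A+A^T)+\frac14B$, where $A$ and $B$ have zero diagonal and
$$A_{ii'}=\sum_{\alpha(z)\neq i}\xi(z)\,\xi(g_{i'}^{-1}g_iz),\qquad0\leq B_{ii'}\leq\sqrt{p_ip_{i'}}.$$
Thus $\|B\|_2^2\leq\epsilon^2-\sigma$.

Let $p_{i'i}$ be the sum of $\xi(x)^2$ over the reduced words beginning with $g_{i'}^{-1}g_i$, so that $\sum_{i\neq i'}p_{i'i}\leq p_{i'}$. By Cauchy--Schwarz, $A_{ii'}^2\leq(1-p_i)p_{i'i}$. Hence $\|A\|_2^2\leq\epsilon$ and
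$$\sum_{i\neq i'}A_{ii'}A_{i'i}\leq\frac12\sum_{i\neq i'}\big((1-p_{i'})p_{i'i}+(1-p_i)p_{ii'}\big)\leq\sum_i(1-p_i)p_i\leq\epsilon-\sigma.$$
So $\|A+A^T\|_2^2\leq4\epsilon-2\sigma$. By \eqref{eq:square},
$$\|M\|_2^2\leq\tfrac54\big(\epsilon-\tfrac\sigma2\big)+\tfrac5{16}(\epsilon^2-\sigma),$$
and it remains to use $\epsilon^2=\epsilon-t\epsilon$.
\end{proof}

\begin{lemma}\label{lem:single}
For the action $x\mapsto g_ix$ with weights $w_i$, there is a contractive kernel $K$ with $h_K\geq H(w)-\gamma$.
\end{lemma}

\begin{proof}
Take $K_0(x,i)=w_i^{1/4}2^{-[\alpha(x)=i]}$, so that $h_{K_0}(x)=H(w)-4\log2\cdot w_{\alpha(x)}$. The matrix $\Psi_{K_0}(\xi)^*\Psi_{K_0}(\xi)$ has diagonal entries $\sqrt{w_i}(1-\frac34p_i)$ and off-diagonal entries $(w_iw_{i'})^{1/4}M_{ii'}$. By Lemma \ref{lem:haagerup},
$$\|\Psi_{K_0}(\xi)\|_4^4\leq1-\tfrac32m+\tfrac9{16}\mu\sigma+\mu\|M\|_2^2\leq1+\tfrac{25}{16}\mu-\tfrac32m.$$
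Apply Lemma \ref{lem:kernel}(3) with $u(x)=\frac{25}{16}\mu-\frac32w_{\alpha(x)}$. We get
\[h_K\geq H(w)-\big(4\log2-\tfrac32+\tfrac{25}{16}\big)\mu\geq H(w)-\gamma.\qedhere\]
\end{proof}

The last lemma is the one in which the Bell state is singled out.

\begin{lemma}\label{lem:pair}
Assume $\mu\leq1/40$. For the action $x\mapsto g_ixg_j^{-1}$ with weights $w_iw_j$, there is a contractive kernel $K$ with
$$h_K(e)=2H(w)-\Delta,\qquad h_K(x)\geq2H(w)-2\gamma\quad\text{for }x\neq e.$$
\end{lemma}

\begin{proof}
Put $K_0(e,i,i)=w_iq^{-1/4}$, and for all other triples
$$K_0(x,i,j)=(w_iw_j)^{1/4}\,2^{-[\alpha(x)=i]-[\beta(x)=j]}.$$
Then $h_{K_0}(e)=2H(w)-\Delta$, and $h_{K_0}(x)=2H(w)-4\log2\cdot(w_{\alpha(x)}+w_{\beta(x)})$ for $x\neq e$. We shall prove that
\begin{equation}\label{eq:pair}
\|\Psi_{K_0}(\xi)\|_4^4\leq1+\big(\tfrac{25}8\mu+8\mu^2\big)\epsilon-\tfrac32(m+m').
\end{equation}
The lemma then follows from Lemma \ref{lem:kernel}(3), with $u(e)=0$ and
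$$u(x)=\tfrac{25}8\mu+8\mu^2-\tfrac32(w_{\alpha(x)}+w_{\beta(x)})\qquad(x\neq e).$$

Let $v\in\mathbb R^{k^2}$ be the row of $\Psi_{K_0}(\xi)$ indexed by $e$. Let $\Psi'$ be the matrix of the other rows, and $X=\Psi'^*\Psi'$. Then
\begin{equation}\label{eq:split}
\|\Psi_{K_0}(\xi)\|_4^4=\|X+vv^*\|_2^2=\|X\|_2^2+2\|\Psi'v\|^2+\|v\|^4.
\end{equation}
The entry of $\Psi'$ in row $y\neq e$ and column $(i,j)$ comes from $x=g_i^{-1}yg_j$, and never from an exceptional triple $(e,i,i)$. For this $x$, we have $\alpha(x)=i$ exactly when $y$ does not begin with $g_i$, and $\beta(x)=j$ exactly when $y$ does not end with $g_j^{-1}$.

\textbf{Step 1: diagonal entries of $X$.} We have $0\leq X_{ij,ij}\leq\sqrt{w_iw_j}\,(\kappa_{ij}-t[i=j])$, where
$$\kappa_{ij}=\sum_x\xi(x)^2\,4^{-[\alpha(x)=i]-[\beta(x)=j]}=1-\tfrac34(p_i+p'_j)+\tfrac9{16}\rho_{ij}$$
and $\rho_{ij}$ is the sum of $\xi(x)^2$ over the $x$ with $\alpha(x)=i$ and $\beta(x)=j$. Note that $0\leq1-\kappa_{ij}\leq\frac34(p_i+p_j')$. Write $\kappa^2=1-2(1-\kappa)+(1-\kappa)^2$, and use $\sum\rho_{ij}\leq\epsilon$ and $mm'\leq\mu^2\epsilon$. This gives
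$$\sum_{i,j}w_iw_j\kappa_{ij}^2\leq1-\tfrac32(m+m')+\tfrac9{16}\mu(\sigma+\sigma')+\tfrac94\mu^2\epsilon.$$
The terms $t[i=j]$ change this sum by $t^2q-2t\sum_iw_i^2\kappa_{ii}$, and $\sum_iw_i^2\kappa_{ii}\geq q-\frac32\mu^2\epsilon$. Therefore
\begin{equation}\label{eq:s1}
\sum_{i,j}X_{ij,ij}^2\leq1-\tfrac32(m+m')+\tfrac9{16}\mu(\sigma+\sigma')+\tfrac94\mu^2\epsilon-t^2q-2t\epsilon q+3t\epsilon\mu^2.
\end{equation}

\textbf{Step 2: entries with exactly one index changed.} Let $i\neq i'$. Dropping the factors $2^{-[\beta=j]}$ and substituting $z=yg_j$, we get $0\leq X_{ij,i'j}\leq\sqrt{w_j\mu}\,M_{ii'}$. The entries $X_{ij,ij'}$ are treated in the same way after the inversion $x\mapsto x^{-1}$. By Lemma \ref{lem:haagerup}, the sum of the squares of all these entries is at most
\begin{equation}\label{eq:s2}
\tfrac{25}8\mu\epsilon-\tfrac58t\epsilon\mu-\tfrac{15}{16}\mu(\sigma+\sigma').
\end{equation}

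\textbf{Step 3: entries with both indices changed.} Let $i\neq i'$ and $j\neq j'$. The entry $X_{ij,i'j'}$ is a sum over $y\neq e$ of weighted products $\xi(x)\xi(x')$, with $x=g_i^{-1}yg_j$ and $x'=g_{i'}^{-1}yg_{j'}$. Write $y=y_1zy_2$ in reduced form. Here $y_1$ is the first letter of $y$ if that letter is $g_i$ or $g_{i'}$, and $y_1=e$ otherwise. Likewise $y_2$ is the last letter if that letter is $g_j^{-1}$ or $g_{j'}^{-1}$, and $y_2=e$ otherwise. Then
$$x=(g_i^{-1}y_1)\,z\,(y_2g_j),\qquad x'=(g_{i'}^{-1}y_1)\,z\,(y_2g_{j'}),$$
and these expressions are reduced once each bracket is simplified.

If $y_1=g_i$ or $y_1=g_{i'}$, both indices $i,i'$ occur in the bracket of one word, the bracket of the other word is empty, and the kernels contribute a factor $\frac12$. If $y_1=e$, one index occurs in each word, and the factor is $\frac14$. The same holds on the right.

In each of the nine cases, the four indices are thus divided into two lists $I$ and $I'$. Apart from the factors just described and $(w_iw_jw_{i'}w_{j'})^{1/4}\leq\mu$, the contribution is at most
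$$\sum_z\Xi(z,I)\,\Xi'(z,I').$$
Here $\Xi(z,I)=\xi(x)$ if the expression for $x$ is reduced and $\Xi(z,I)=0$ otherwise, and similarly for $\Xi'$. A reduced word $x$ determines $(z,I)$, so $\Xi$ has $\ell^2$-norm at most $1$, and at most $\sqrt\epsilon$ if $I$ is not empty. The same holds for $\Xi'$. One of the two lists is not empty. By Cauchy--Schwarz, the contribution has $\ell^2$-norm at most $\sqrt\epsilon$ as a function of the four indices. The factors add up to $(\frac12+\frac12+\frac14)^2$. So the sum of the squares of these entries is at most
\begin{equation}\label{eq:s3}
\big(\tfrac54\big)^4\mu^2\epsilon\leq\tfrac52\mu^2\epsilon.
\end{equation}

\textbf{Step 4: the row $v$.} Write $v=v_0+v_1$, where $v_0$ collects the entries with $i=j$. These entries are $\sqrt t\,w_iq^{-1/4}$, and the others are $\frac14(w_iw_j)^{1/4}\xi(g_i^{-1}g_j)$. Hence
$$\|v_0\|^2=t\sqrt q,\qquad\|v_1\|^2\leq\tfrac1{16}\mu\epsilon.$$

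We claim that $\|\Psi'c\|\leq\frac94\sqrt\mu\,\|c\|$ for every $c\in\mathbb R^{k^2}$. Split the sum defining $(\Psi'c)(y)$ according to whether $y$ begins with $g_i$ and whether it ends with $g_j^{-1}$. In each of the four cases, the indices $i,j$ are divided into a list $I$ of those occurring at the ends of $y$, and a list $I'$ of those occurring at the ends of $x$. With $z$ the common middle part, $y$ determines $(z,I)$ and $x$ determines $(z,I')$. The kernel is at most $\sqrt\mu\,2^{-|I'|}$. By Cauchy--Schwarz in $I'$, this case contributes a vector of norm at most $\sqrt\mu\,2^{-|I'|}\|c\|\|\xi\|$. The factors $2^{-|I'|}$ add up to $\frac94$, which proves the claim.

If $c$ is supported on $i=j$, the coefficient $\xi(e)$ does not occur in $\Psi'c$, so we gain a factor $\sqrt\epsilon$. Consequently
$$\|\Psi'v\|\leq\tfrac94\sqrt{\mu\epsilon}\,\big(\sqrt t\,q^{1/4}+\tfrac14\sqrt\mu\big).$$
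By \eqref{eq:square},
$$2\|\Psi'v\|^2+\|v\|^4\leq t^2q+\big(\tfrac{405}{32}+\tfrac18\big)t\epsilon\mu\sqrt q+\big(\tfrac{405}{128}+\tfrac1{256}\big)\mu^2\epsilon.$$
The first bracket is less than $13$, and $13\mu\sqrt q\leq2q+22\mu^2$. So
\begin{equation}\label{eq:s4}
2\|\Psi'v\|^2+\|v\|^4\leq t^2q+2t\epsilon q+22t\epsilon\mu^2+\tfrac{13}4\mu^2\epsilon.
\end{equation}

We now insert \eqref{eq:s1}--\eqref{eq:s4} into \eqref{eq:split}. The terms containing $q$ cancel, and $\sigma+\sigma'$ has a negative coefficient. What remains is at most the right-hand side of \eqref{eq:pair} plus $t\epsilon\mu(25\mu-\frac58)$. This last term is non-positive for $\mu\leq1/40$, which completes the proof.
\end{proof}

\section{Conclusions and final remarks}\label{sec:conclusions}

For fixed $k$, the outputs computed in \cite{cfn2} form one segment in the limiting set of all outputs. Under \eqref{eq:condition}, the endpoint $Z_{\mathrm{Bell}}$ of this segment minimizes the entropy over the whole set, and its tensor powers do the same for every number of conjugate pairs.

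For equal weights, the smallest $k_0$ such that the Bell state is optimal for all $k\geq k_0$ satisfies $161\leq k_0\leq299$. The gap comes from the legs that carry no Bell pair. To leading order in $1/k$, our bound allows such a leg to lower the entropy by $(4\log2+\frac1{16})/k\approx2.835/k$, while the input of Proposition \ref{prop:small} achieves $(4\log4-3)/k\approx2.545/k$. We expect that this input is optimal, also for tensor powers, and that $k_0=161$. We have not proved this. For $k\leq298$, Theorem \ref{thm:sets} reduces the limiting form of \eqref{eq:conj} to a question about the free group.

Finally, the order of the limits matters. Our condition on the weights does not depend on $r$, but we let $n\to\infty$ with $r$ fixed. The results therefore do not determine the regularized minimum output entropy at a given dimension $n$. They also do not cover the second regime of \cite{cfn2}, in which $k$ is proportional to $n$.

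\end{document}
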